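\documentclass[12pt]{amsart}

\usepackage{a4wide}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[The boundary of hyperbolicity beyond \(C^{1}\)]
{The boundary of hyperbolicity \\ for symplectic diffeomorphisms beyond \(C^{1}\)}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the failure of uniform hyperbolicity for smooth symplectic diffeomorphisms in the \(C^{r}\) topology, \(1<r<7/5\). On a closed surface, we show that every area-preserving diffeomorphism which is not Anosov is approximated by diffeomorphisms with elliptic points and by diffeomorphisms with homoclinic tangencies. In these topologies this gives Newhouse's dichotomy, and proves the density conjecture of Palis and the stability conjecture for conservative surface maps. In any dimension, we show that a bounded family of periodic orbits is uniformly hyperbolic unless one of them bifurcates under an arbitrarily \(C^{r}\) small perturbation.
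\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper is about the obstructions to uniform hyperbolicity, and about whether they can always be detected by \emph{periodic orbits}.

\subsection{The boundary of hyperbolicity}

\subsubsection{Basic background}
Cao, Luzzatto and Rios \cite{CLR} proved that the horseshoe of a strongly dissipative \(C^{2}\) H\'enon-like family stays hyperbolic until a tangency appears between invariant manifolds of the fixed points. For the H\'enon family itself this is due to Bedford and Smillie \cite{BS1,BS2} for small Jacobian, and to Arai and Ishii \cite{AraIsh} for every Jacobian.

These results concern one particular piece of the boundary of hyperbolicity, and other pieces are less simple. A tangency may be cubic \cite{BDV}, and it may involve invariant manifolds of non-periodic points, so that the bifurcating map is Kupka--Smale \cite{HMS}. The general expectation is that a periodic bifurcation can nevertheless be found arbitrarily close by. For surfaces, the \emph{density conjecture} of Palis \cite{Pal} states that every diffeomorphism is \(C^{r}\) approximated by a hyperbolic one or by one with a homoclinic tangency. The related \emph{stability conjecture} states that \(C^{r}\) structurally stable diffeomorphisms are hyperbolic.

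\subsubsection{\(C^{1}\) methods}
For \(r=1\) the stability conjecture is a theorem of Ma\~n\'e \cite{Man}, and the density conjecture on surfaces is a theorem of Pujals and Sambarino \cite{PS1}. The conservative case goes back to Newhouse \cite{New}, who showed that a \(C^{1}\) generic area-preserving diffeomorphism is either Anosov or has a dense set of elliptic periodic points. Contreras and Mazzucchelli \cite{CM} proved the stability conjecture for geodesic flows of surfaces, in the topology on metrics which corresponds to \(C^{1}\) perturbations of the flow.

\subsubsection{Higher regularity}
All these arguments use some form of Franks' lemma \cite{Fra}, which modifies the derivative independently at the points of a periodic orbit. To change the derivative by \(\eta\) at a point lying at distance \(s\) from the rest of the orbit costs \(\eta s^{1-r}\) in the \(C^{r}\) norm. One has no control of \(s\), so the method stops at \(r=1\); see \cite{Puj} for a discussion.

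For area-preserving maps of surfaces, the other classical \(C^{1}\) tool, the closing lemma, is now available in the \(C^{\infty}\) topology \cite{AsaIri,CPZ,EH}. It says nothing about the type of the periodic orbits it produces. To our knowledge, neither Newhouse's dichotomy nor the conservative versions of the two conjectures were known for any \(r>1\).

\subsection{Area-preserving diffeomorphisms}
Throughout the paper we fix
\[
1\leq r<7/5 .
\]

\begin{theorem}\label{thm:surface}
Let \(f\) be a \(C^{\infty}\) area-preserving diffeomorphism of a closed connected oriented surface, and suppose that \(f\) is not Anosov. For each of the following properties, \(f\) is a \(C^{r}\) limit of \(C^{\infty}\) area-preserving diffeomorphisms with that property:
\begin{enumerate}
\item there is an elliptic periodic point in a prescribed non-empty open set;
\item there is a homoclinic tangency;
\item there is an open disc of periodic points.
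\end{enumerate}
\end{theorem}

Item (2) is the conservative density conjecture. The first corollary contains the conservative stability conjecture.

\begin{corollary}\label{cor:stable}
For a \(C^{\infty}\) area-preserving diffeomorphism \(f\) of a closed connected oriented surface, the following are equivalent:
\begin{enumerate}
\item \(f\) is Anosov;
\item \(f\) is \(C^{r}\) structurally stable;
\item \(f\) is \(C^{r}\) stably ergodic;
\item \(f\) is \(C^{r}\) robustly transitive.
\end{enumerate}
In \emph{(2)--(4)} only \(C^{\infty}\) area-preserving perturbations are considered.
\end{corollary}

Smooth maps are not dense in a H\"older space, so for generic statements we use the closure \(\mathcal D^{r}\) of the set of \(C^{\infty}\) area-preserving diffeomorphisms in the space of \(C^{r}\) diffeomorphisms of the surface. This is a Baire space.

\begin{corollary}\label{cor:generic}
A generic element of \(\mathcal D^{r}\) is either Anosov or has a dense set of elliptic periodic points.
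\end{corollary}

\subsection{Symplectic diffeomorphisms in any dimension}
Except for the closing lemma, the argument works in all dimensions.

\begin{theorem}\label{thm:symp}
Let \(f\) be a \(C^{2}\) symplectic diffeomorphism of a symplectic manifold \(M\).
\begin{enumerate}
\item Let \(\mathcal P\) be a relatively compact union of periodic orbits. If \(\overline{\mathcal P}\) is not uniformly hyperbolic, then \(f\) is a \(C^{r}\) limit of symplectic diffeomorphisms with a non-hyperbolic periodic orbit arbitrarily close to \(\mathcal P\).
\item If \(M\) is closed and \(f\) is a \(C^{2}\) limit of symplectic Anosov diffeomorphisms without being Anosov, then \(f\) is a \(C^{r}\) limit of symplectic diffeomorphisms with a non-hyperbolic periodic orbit.
\end{enumerate}
\end{theorem}

Item (1) applies to any bounded homoclinic class, for example of an area-preserving H\'enon-like map of the plane. No assumption is made on Lyapunov exponents or on the nature of the tangencies.

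\subsection{Basic definitions}

\subsubsection{Uniform hyperbolicity}
A compact invariant set is \emph{uniformly hyperbolic} if over it there is an invariant splitting \(E^{s}\oplus E^{u}\), and there are \(C,\lambda>0\), such that \(\|Df^{k}|E^{s}\|\) and \(\|Df^{-k}|E^{u}\|\) are at most \(Ce^{-\lambda k}\) for all \(k\geq0\). Such a splitting is automatically continuous. If the set is the whole manifold then \(f\) is \emph{Anosov}. A periodic point of an area-preserving map is \emph{elliptic} if its multipliers are not real.

\subsubsection{Topologies}
All norms of maps are computed in a fixed finite atlas. For \(r=1+\alpha\) with \(0<\alpha<1\), the \(C^{r}\) norm is the \(C^{1}\) norm plus the \(\alpha\)-H\"older constant of the derivative.

\subsubsection{The gap}
Fix a Riemannian metric. Let \(z_{k}=f^{k}(z)\) be a periodic orbit and let \(N\) be a multiple of its period. On sequences \(u=(u_{k})_{k\in\Z/N}\) with \(u_{k}\in T_{z_{k}}M\), equipped with the \(\ell^{2}\) norm, consider the operator
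\begin{equation}\label{D}
(Du)_{k}=u_{k}-A_{k-1}u_{k-1},\qquad A_{k}=Df(z_{k}).
\end{equation}

\begin{definition}
The \emph{gap} \(\gamma(f,z)\) is the infimum of \(\|Du\|/\|u\|\) over all such \(N\) and all \(u\neq0\).
\end{definition}

This way of measuring hyperbolicity is due to Mather \cite{Mat}. For twist maps it corresponds to the phonon gap of \cite{AMB}.

\subsection{A quantitative version}
Theorems \ref{thm:surface} and \ref{thm:symp} follow from the next result, which takes the place of Franks' lemma. Its essential feature is that the constants depend \emph{neither on the period nor on the distances between the points of the orbit}.

\begin{theorem}\label{thm:main}
Let \(K\) be a compact subset of a symplectic manifold, \(K'\) a compact neighbourhood of \(K\), and \(\Lambda>0\). There are \(C,\gamma_{0}>0\) with the following property. Let \(f\) be a symplectic diffeomorphism with \(C^{2}\) norm at most \(\Lambda\) on \(K'\), and let \(z\) be a periodic point with orbit in \(K\) such that \(\gamma(f,z)<\gamma\leq\gamma_{0}\). Then there are a compactly supported \(C^{\infty}\) Hamiltonian diffeomorphism \(h\) and a non-hyperbolic periodic point \(\tilde z\) of \(h\circ f\) such that
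\[
\|h-\id\|_{C^{r}}\leq C\gamma^{(7-5r)/2}
\quad\text{and}\quad
d\big((h\circ f)^{k}(\tilde z),f^{k}(z)\big)\leq C\gamma\ \text{ for all } k .
\]
\end{theorem}

There is no claim that \(7/5\) is optimal. The results do not cover dissipative maps, since the proof uses in an essential way the symmetry of a certain Green operator, and this comes from the symplectic structure.

\subsection{Overview of the paper}
In Section \ref{sec:gap} we show that a uniform gap implies uniform hyperbolicity. In Section \ref{sec:linear} we consider a periodic sequence of symplectic matrices with a small gap \(g\). We find a \emph{window} of about \(1/g\) indices such that a rotation of order \(g\) at these indices destroys hyperbolicity, provided that the matrices are nowhere rotated by more than \(g/2\) in the opposite direction. The monotone effect of rotations is familiar from work of Herman \cite{Her}. The tools are borrowed from the theory of Schr\"odinger operators: the Combes--Thomas estimate \cite{CT}, localization by cut-off functions, and the Birman--Schwinger principle.

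Section \ref{sec:pert} contains the main new step. We realize such rotations by a rapidly oscillating Hamiltonian whose Hessian is positive at the points of the window and only slightly negative anywhere else. This makes it unnecessary to separate these points from the rest of the orbit. The perturbation may move the orbit by much more than the wavelength of the oscillations, so the Hamiltonian and the new orbit are found \emph{simultaneously}, by a fixed point argument. In Section \ref{sec:proofs} we deduce the remaining statements.

\section{The gap and uniform hyperbolicity}\label{sec:gap}

This section uses no symplectic structure and its content is classical. We give the proofs because we need the dependence on the constants.

\begin{proposition}\label{prop:gap}
Let \(f_{j}\to f\) in the \(C^{1}\) topology and let \(\gamma>0\). Let \(\mathcal P_{j}\) be a union of periodic orbits of \(f_{j}\) with gap at least \(\gamma\), all contained in a fixed compact set. Then the set of accumulation points of sequences \(x_{j}\in\mathcal P_{j}\) is uniformly hyperbolic for \(f\).
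\end{proposition}

\subsection{Weighted estimates}
Let the index set be \(\Z\) or \(\Z/N\). For a sequence of square matrices \(B=(B_{k})\) we write \((D_{B}u)_{k}=u_{k}-B_{k-1}u_{k-1}\). The norm \(\|\cdot\|\) on sequences is the \(\ell^{2}\) norm, and \(\|\cdot\|_{\infty}\) is the supremum norm.

\begin{lemma}\label{lem:weight}
Given \(\Lambda\), there are \(c,C>0\) such that the following holds. Suppose that \(\|A_{k}\|\leq\Lambda\), that \(\|D_{A}^{-1}\|\leq1/\gamma\) with \(\gamma\leq1\), and that \(\|B_{k}-A_{k}\|\leq c\gamma\) for all \(k\). Then \(D_{B}\) is invertible. If \((\theta_{k})\) is a positive sequence, bounded away from \(0\) and \(\infty\), with \(|\log(\theta_{k}/\theta_{k-1})|\leq c\gamma\), then
\begin{equation}\label{weighted}
\|\theta u\|\leq\frac{2}{\gamma}\,\|\theta D_{B}u\| .
\end{equation}
If the index set is \(\Z/N\), then also
\begin{equation}\label{sup}
\|u\|_{\infty}\leq C\gamma^{-3/2}\|D_{B}u\|_{\infty}.
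\end{equation}
\end{lemma}

\begin{proof}
The operator \(\theta D_{B}\theta^{-1}\) is obtained from \(D_{A}\) by replacing \(A_{k-1}\) with \((\theta_{k}/\theta_{k-1})B_{k-1}\). For \(c\) small it is therefore within \(\gamma/2\) of \(D_{A}\), and so has an inverse of norm at most \(2/\gamma\). This proves \eqref{weighted}.

Now fix \(j\in\Z/N\) and take \(\theta_{k}=e^{-c\gamma\,d(k,j)}\). Then \(\|\theta\|\leq C\gamma^{-1/2}\), and
\[
|u_{j}|\leq\|\theta u\|\leq\frac2\gamma\,\|\theta\|\,\|D_{B}u\|_{\infty}. \qedhere
\]
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
We may assume \(\gamma\leq1\). The set in question is compact and invariant. Let \(x\) be one of its points and define \(D\) by \eqref{D} along the orbit of \(x\), with index set \(\Z\).

For the periodic orbits in \(\mathcal P_{j}\) and all admissible \(N\) we have \(\|Du\|\geq\gamma\|u\|\). Since these operators act on finite-dimensional spaces, we also have \(\|D^{*}u\|\geq\gamma\|u\|\). As \(N\) can be taken arbitrarily large, both inequalities pass to the limit for finitely supported sequences along the orbit of \(x\). Hence \(D\) is invertible on \(\ell^{2}(\Z)\), with \(\|D^{-1}\|\leq1/\gamma\).

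Given \(v\in T_{x}M\), let \(u\) be the \(\ell^{2}\) solution of \((Du)_{0}=v\) and \((Du)_{k}=0\) for \(k\neq0\). We apply \eqref{weighted} with \(\theta_{k}=e^{c\gamma\min\{|k|,R\}}\) and let \(R\to\infty\). This gives
\[
|u_{k}|\leq\frac2\gamma\, e^{-c\gamma|k|}\,|v| .
\]
Put \(v^{s}=u_{0}\) and \(v^{u}=-A_{-1}u_{-1}\). Then \(v=v^{s}+v^{u}\), and we have \(Df^{k}v^{s}=u_{k}\) and \(Df^{-k}v^{u}=-u_{-k}\) for \(k\geq1\).

Let \(E^{s}_{x}\) and \(E^{u}_{x}\) be the spaces of vectors whose forward, respectively backward, orbit is square summable. They are invariant, we have just seen that they span \(T_{x}M\), and they intersect trivially because \(D\) is injective. Thus \(v=v^{s}\) for \(v\in E^{s}_{x}\) and \(v=v^{u}\) for \(v\in E^{u}_{x}\), and the bound on \(u_{k}\) is the required estimate.
\end{proof}

\section{A linear criterion for the loss of hyperbolicity}\label{sec:linear}

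In this section we fix a sequence \((A_{k})_{k\in\Z/N}\) of symplectic matrices of \(\R^{2n}\) for which \(D=D_{A}\) is invertible. We denote by \(J\) the standard complex structure and by \(\omega(u,v)=\langle Ju,v\rangle\) the symplectic form, both on \(\R^{2n}\) and on the space of sequences.

\subsection{The Green operator}
Write \(D=I-\mathcal A\), where \((\mathcal Au)_{k}=A_{k-1}u_{k-1}\). The operator \(\mathcal A\) preserves \(\omega\). We define
\[
G=\tfrac12(I+\mathcal A)D^{-1}J=\big(D^{-1}-\tfrac12I\big)J .
\]
In other words,
\begin{equation}\label{green}
Du=Jw\quad\Longrightarrow\quad Gw=\tfrac12(u+\mathcal Au)=u-\tfrac12Jw .
\end{equation}
The expression
\[
\omega\big((I+\mathcal A)u,(I-\mathcal A)u'\big)=\omega(\mathcal Au,u')+\omega(\mathcal Au',u)
\]
is symmetric in \(u\) and \(u'\). Hence \(J(I+\mathcal A)D^{-1}\) is a symmetric operator, and so is its conjugate \(2G\). We put
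\[
g=1/\|G\| ,
\]
and assume that \(g\leq1\). Note that \(\|D^{-1}\|\) differs from \(1/g\) by at most \(1/2\).

For a symmetric matrix \(S\) with \(\|S\|<1\), the Cayley transform
\[
\mathcal C(S)=\big(I-\tfrac12JS\big)^{-1}\big(I+\tfrac12JS\big)
\]
is symplectic. Conversely, every symplectic matrix \(R\) near the identity equals \(\mathcal C(S)\) for a unique small symmetric \(S\), namely
\begin{equation}\label{cayley}
S=2J^{-1}(R-I)(R+I)^{-1}=J^{-1}(R-I)+O(\|R-I\|^{2}).
\end{equation}
The main result of this section is the following. Inequalities between symmetric matrices are meant in the sense of quadratic forms.

\begin{proposition}\label{prop:linear}
There are a sign \(\sigma=\pm1\) and a set \(W\subset\Z/N\), with at most \(42/g\) elements, with the following property. Let \((S^{\tau}_{k})_{k\in\Z/N}\) be symmetric matrices of norm less than \(1\), depending continuously on a parameter \(\tau\) in a connected space. Suppose that
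\begin{enumerate}
\item \(\sigma S^{\tau}_{k}\geq-\frac g2 I\) for all \(k\) and all \(\tau\);
\item for some \(\tau\), we have \(S^{\tau}_{k}=0\) for all \(k\);
\item for some \(\tau\), we have \(\sigma S^{\tau}_{k}\geq4gI\) for all \(k\in W\).
\end{enumerate}
Then for some \(\tau\) the equation \(u_{k}=\mathcal C(S^{\tau}_{k})A_{k-1}u_{k-1}\), \(k\in\Z/N\), has a non-zero solution.
\end{proposition}

\subsection{The window}
Since \(G\) is symmetric, we can choose \(\sigma\) so that \(\sigma/g\) is an eigenvalue of \(G\). The eigenvector may be spread over the whole orbit, and our first task is to localize it.

\begin{lemma}\label{lem:window}
There are a set \(W\) with at most \(42/g\) elements and a sequence \(w\) such that \(w\) and \(v=Gw\) are supported in \(W\), \(v\neq0\), and
\[
\|\sigma w-gv\|\leq\frac g2\,\|v\| .
\]
\end{lemma}

\begin{proof}
Let \(w^{0}\) be an eigenvector and \(v^{0}=Gw^{0}\), so that \(w^{0}=\sigma gv^{0}\). Put \(\ell=\lceil20/g\rceil\). If \(N\leq2\ell\) we take \(W=\Z/N\) and \(w=w^{0}\).

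Otherwise consider, for \(j\in\Z/N\), the cut-off function
\[
\chi_{k}=\max\{0,\,1-d(k,j)/\ell\},\qquad d_{k}=\chi_{k}-\chi_{k-1}.
\]
We have \(\sum_{k}\chi_{k}^{2}\geq2\ell/3\) and \(\sum_{k}d_{k}^{2}=2/\ell\). Averaging over \(j\), we find a value of \(j\) for which \(\chi v^{0}\neq0\) and
\begin{equation}\label{average}
\|dv^{0}\|\leq\frac{\sqrt3}{\ell}\,\|\chi v^{0}\|\leq\frac g{10}\,\|\chi v^{0}\| .
\end{equation}
Both \(\chi\) and \(d\) are supported in a set \(W\) of \(2\ell\leq42/g\) elements.

Let \(u^{0}=D^{-1}Jw^{0}\) and \(p=\mathcal Au^{0}\). By \eqref{green} we have \(p=v^{0}-\frac12Jw^{0}\), so \(|p_{k}|\leq2|v^{0}_{k}|\). Put \(u=\chi u^{0}\) and \(w=J^{-1}Du\). Since \(\mathcal Au=\chi p-dp\), formula \eqref{green} gives
\[
w=\chi w^{0}+dJ^{-1}p,\qquad v=Gw=\chi v^{0}-\tfrac12dp .
\]
These sequences are supported in \(W\). By \eqref{average},
\[
\|\sigma w-gv\|\leq\big(1+\tfrac g2\big)\|dp\|\leq\tfrac{3g}{10}\|\chi v^{0}\|
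\quad\text{and}\quad
\|v\|\geq\tfrac9{10}\|\chi v^{0}\| . \qedhere
\]
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
We regard \(S=(S^{\tau}_{k})\) as a block diagonal operator. The equation in the statement can be written as
\[
Du=\tfrac12JS(u+\mathcal Au).
\]
It is enough to find \(\tau\) and \(y\neq0\) such that
\begin{equation}\label{BS}
GSy=y .
\end{equation}
Indeed, in that case \(u=D^{-1}JSy\) satisfies \(\frac12(u+\mathcal Au)=y\) by \eqref{green}, and so is a non-zero solution. Equation \eqref{BS} does not change if \(G\) and \(S\) are both multiplied by \(\sigma\). Multiplying also the sequence \(w\) of Lemma \ref{lem:window} by \(\sigma\), we may therefore assume that \(\sigma=1\).

Define the symmetric operators
\[
G_{1}=\big(I+\tfrac g2G\big)^{-1}G
\quad\text{and}\quad
P=S+\tfrac g2I .
\]
The first is well defined because \(\|G\|=1/g\), and the second is non-negative by (1). Let \(\mu(\tau)\) be the largest eigenvalue of \(P^{1/2}G_{1}P^{1/2}\). It is a continuous function of \(\tau\). If \(\mu(\tau)=1\) then \(G_{1}Py=y\) for some \(y\neq0\), and multiplying by \(I+\frac g2G\) gives \eqref{BS}. By connectedness it remains to show that \(\mu\) takes values on both sides of \(1\).

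At the parameter given by (2) we have \(P=\frac g2I\). The eigenvalues of \(P^{1/2}G_{1}P^{1/2}\) are then of the form \(t/(1+t)\) with \(|t|\leq1/2\), so \(\mu\leq1/3\).

At the parameter given by (3), take \(w\) and \(v\) from Lemma \ref{lem:window} and put \(w_{1}=w+\frac g2v\). This sequence is supported in \(W\). From \(Gw_{1}=(I+\frac g2G)v\) we get \(G_{1}w_{1}=v\). Moreover \(\|w_{1}-\frac{3g}2v\|\leq\frac g2\|v\|\), which gives
\[
\langle v,w_{1}\rangle\geq g\|v\|^{2}
\quad\text{and}\quad
\|w_{1}\|\leq2g\|v\| .
\]
On sequences supported in \(W\) we have \(P\geq4gI\). Hence \(w_{1}=P^{1/2}y\) for some \(y\neq0\) supported in \(W\), with \(\|y\|^{2}\leq\|w_{1}\|^{2}/(4g)\leq g\|v\|^{2}\). Therefore
\[
\langle P^{1/2}G_{1}P^{1/2}y,y\rangle=\langle v,w_{1}\rangle\geq\|y\|^{2},
\]
and \(\mu\geq1\).
\end{proof}

\section{The perturbation}\label{sec:pert}

In this section we prove Theorem \ref{thm:main}. In Section \ref{sec:ham} we construct the oscillating Hamiltonians, and in Section \ref{sec:const} we choose their parameters. In Section \ref{sec:orbit} we find a connected family of perturbations together with periodic orbits, and in Section \ref{sec:deriv} we apply Proposition \ref{prop:linear} to this family.

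The letter \(C\) and the symbol \(O(\cdot)\) refer to constants which depend only on \(M\), \(K\), \(K'\) and \(\Lambda\).

\subsection{Oscillating Hamiltonians}\label{sec:ham}
Fix compactly supported smooth functions \(\xi_{1},\dots,\xi_{q}\) on \(M\) whose differentials span the cotangent space at every point of \(K'\). Fix finitely many Darboux charts covering their supports, each of which extends to a neighbourhood of the compact closure of its domain. After multiplying the \(\xi_{i}\) by a constant we have, in each of these charts,
\begin{equation}\label{span}
\sum_{i}d\xi_{i}\otimes d\xi_{i}\geq I\quad\text{on } K' .
\end{equation}
Gradients and Hessians are always taken in these charts, and we use the convention that the Hamiltonian vector field of \(H\) is \(J\nabla H\).

\begin{proposition}\label{prop:ham}
Let \(L\geq1\) be an integer, \(m\geq L\), and \(0<\rho\leq1\). There is a family of functions \(H_{y}\colon M\to\R\), indexed by \(y=(y_{1},\dots,y_{L})\in M^{L}\), which are jointly smooth in all variables, are constant outside a fixed compact set, and satisfy:
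\begin{enumerate}
\item \(|\nabla H_{y}|\leq C\rho\), \ \(\|\Hess H_{y}\|\leq C\) \ and \ \(\|D^{3}H_{y}\|\leq Cm/\rho\);
\item \(\Hess H_{y}\geq-C(L/m+\rho)I\) everywhere;
\item \(\Hess H_{y}(y_{k})\geq\big(\frac12-C(L/m+\rho)\big)I\) whenever \(y_{k}\in K'\).
\end{enumerate}
\end{proposition}

Notice that the points \(y_{k}\) may be arbitrarily close to each other.

\begin{proof}
We begin in one variable. The \(\pi\)-periodic function
\[
\beta(t)=(1+m^{2}\sin^{2}t)^{-1}
\]
satisfies \(\beta(0)=1\) and \(|\beta'|\leq m\beta\), and its mean is \((1+m^{2})^{-1/2}\leq1/m\). For \(a\in\R^{L}\) put
\[
B_{a}(t)=\sum_{k=1}^{L}\beta(t-a_{k}),\qquad \varphi_{a}=\frac{B_{a}}{1+B_{a}},
\]
and let \(\bar\varphi_{a}\) be the mean of \(\varphi_{a}\). Then
\[
0\leq\varphi_{a}\leq1,\qquad |\varphi_{a}'|\leq m,\qquad \varphi_{a}(a_{k})\geq\tfrac12,\qquad \bar\varphi_{a}\leq L/m .
\]
Let \(\psi_{a}\) be the \(\pi\)-periodic function with zero mean such that \(\psi_{a}''=\varphi_{a}-\bar\varphi_{a}\). It depends smoothly on \(a\), and \(|\psi_{a}'|\leq\pi\).

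Now define
\[
H_{y}(x)=\rho^{2}\sum_{i=1}^{q}\psi_{a^{i}}\big(\xi_{i}(x)/\rho\big),
\qquad
a^{i}=\big(\xi_{i}(y_{k})/\rho\big)_{k=1}^{L}.
\]
Item (1) follows by differentiation. Moreover
\[
\Hess H_{y}(x)=\sum_{i}\varphi_{a^{i}}\big(\xi_{i}(x)/\rho\big)\,d\xi_{i}\otimes d\xi_{i}+O(L/m+\rho).
\]
The sum is non-negative everywhere. At \(x=y_{k}\in K'\) it is at least \(\frac12I\), by \eqref{span}. This proves (2) and (3).
\end{proof}

\subsection{Fixing the constants}\label{sec:const}

\subsubsection{Coordinates along the orbit}
Let \(f\), \(z\) and \(\gamma\) be as in Theorem \ref{thm:main}. Choose a multiple \(N\) of the period for which \(\|Du\|<\gamma\|u\|\) for some \(u\). If \(D\) is not invertible then \(z\) is not hyperbolic and we take \(h=\id\). So we assume that \(D\) is invertible.

For each \(k\in\Z/N\), choose one of the Darboux charts which contains a ball of fixed radius around \(z_{k}\), and translate it so that \(z_{k}\) is the origin. In these coordinates \(f\) is given, on balls of a fixed radius, by symplectic maps \(f_{k}\) with \(f_{k}(0)=0\) and first and second derivatives bounded by \(C\). The matrices \(A_{k}=Df_{k}(0)\) are symplectic, so their inverses are also bounded by \(C\).

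The norms given by the charts are uniformly equivalent to the Riemannian one. Hence the number \(g\) associated to \((A_{k})\) in Section \ref{sec:linear} satisfies
\begin{equation}\label{ggamma}
g\leq C\gamma .
\end{equation}
By the choice of \(\gamma_{0}\) we may thus assume that \(g\) is as small as we like. We have \(\|D^{-1}\|\leq2/g\). Let \(\sigma\) and \(W\) be given by Proposition \ref{prop:linear}, and put \(L=\#W\leq42/g\).

\subsubsection{The three scales}
We set
\[
\delta=c_{1}g,\qquad m=C_{1}L,\qquad \rho=c_{2}g^{3/2},
\]
where the constants are independent of \(g\) and are chosen in this order.

We take \(c_{1}\) so small that, for \(|u|\leq\delta\),
\begin{equation}\label{delta}
\|Df_{k}(u)-A_{k}\|\leq cg/2
\quad\text{and}\quad
\|Df_{k}(u)A_{k}^{-1}-I\|\leq g/10,
\end{equation}
where \(c\) is the constant of Lemma \ref{lem:weight}. We take \(C_{1}\) so large that, for \(g\) small, the error \(C(L/m+\rho)\) in Proposition \ref{prop:ham} is at most \(1/200\). The constant \(c_{2}\) is chosen in Lemma \ref{lem:orbit} below.

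We index the points \(y_{k}\) by \(k\in W\) and use the Hamiltonians
\[
F_{y}=20\,\sigma g\,H_{y}.
\]
By Proposition \ref{prop:ham} they satisfy
\begin{equation}\label{size}
|\nabla F_{y}|\leq Cg\rho,\qquad \|\Hess F_{y}\|\leq Cg,\qquad \|D^{3}F_{y}\|\leq Cgm/\rho,
\end{equation}
and
\begin{equation}\label{convex}
\sigma\Hess F_{y}\geq-\tfrac g{10}I\ \text{ everywhere},\qquad
\sigma\Hess F_{y}(y_{k})\geq9gI\ \text{ if } y_{k}\in K' .
\end{equation}

\subsection{Finding the orbit}\label{sec:orbit}

\subsubsection{A perturbation adapted to a sequence of points}
Consider the compact convex set
\[
\mathcal B=\{u=(u_{k})_{k\in\Z/N}:\ \|u\|_{\infty}\leq\delta\}.
\]
We think of \(u_{k}\) as a point of \(M\) near \(z_{k}\). Given \(u\in\mathcal B\), let \(y(s)\in M^{W}\), \(0\leq s\leq1\), be the solution of the system
\[
\dot y_{k}=J\nabla F_{y}(y_{k}),\qquad y_{k}(0)=f_{k-1}(u_{k-1}),\qquad k\in W .
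\]
Let \(h_{t,u}\) be the flow from time \(0\) to time \(t\in[0,1]\) of the time-dependent Hamiltonian \(F_{y(s)}\). It is a compactly supported \(C^{\infty}\) Hamiltonian diffeomorphism, and depends continuously on \((t,u)\) in the \(C^{1}\) topology. By uniqueness of solutions,
\begin{equation}\label{follow}
h_{s,u}(y_{k}(0))=y_{k}(s).
\end{equation}
In other words, the places where the Hamiltonian is convex travel with the points of the window.

By \eqref{size}, no point moves by more than \(Cg\rho\). In particular \(y_{k}(s)\) remains in \(K'\) and in the chart at \(z_{k}\). Since \(m/\rho\leq Cg^{-5/2}\), the variational equations give
\[
\|h_{t,u}-\id\|_{C^{1}}\leq Cg
\quad\text{and}\quad
\|D^{2}h_{t,u}\|\leq Cg^{-3/2}.
\]
Interpolating between these bounds, we obtain
\begin{equation}\label{norm}
\|h_{t,u}-\id\|_{C^{r}}\leq Cg^{2-r}g^{-3(r-1)/2}=Cg^{(7-5r)/2}.
\end{equation}

\subsubsection{The fixed point argument}
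We now look for sequences which are true orbits of the perturbation that they themselves define. We use Browder's parametric version of Brouwer's theorem \cite{Bro}: if \(\mathcal B\) is a non-empty compact convex subset of a finite-dimensional space and \(\Phi\colon[0,1]\times\mathcal B\to\mathcal B\) is continuous, then the set \(\{(t,u):\Phi(t,u)=u\}\) has a connected component which meets both \(\{t=0\}\) and \(\{t=1\}\).

\begin{lemma}\label{lem:orbit}
If \(c_{2}\) is small enough, there is a connected set \(\mathcal T\subset[0,1]\times\mathcal B\), containing \((0,0)\) and a point with \(t=1\), such that for every \((t,u)\in\mathcal T\) the sequence \(u\) is an orbit of \(h_{t,u}\circ f\).
\end{lemma}

\begin{proof}
For \((t,u)\in[0,1]\times\mathcal B\) put
\[
B_{k}(u)=\int_{0}^{1}Df_{k}(su_{k})\,ds,
\qquad
e_{k}(t,u)=h_{t,u}\big(f_{k-1}(u_{k-1})\big)-f_{k-1}(u_{k-1}).
\]
Since \(f_{k}(u_{k})=B_{k}(u)u_{k}\), the sequence \(u\) is an orbit of \(h_{t,u}\circ f\) if and only if
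\[
D_{B(u)}u=e(t,u).
\]
By \eqref{delta} we can apply Lemma \ref{lem:weight} with \(g/2\) in place of \(\gamma\). Thus \(\Phi(t,u)=D_{B(u)}^{-1}e(t,u)\) is well defined and continuous. By \eqref{sup} and the bound \(\|e\|_{\infty}\leq Cg\rho\),
\[
\|\Phi(t,u)\|_{\infty}\leq Cg^{-3/2}\cdot g\rho=Cc_{2}g .
\]
Here \(C\) does not depend on \(c_{2}\). For \(c_{2}\) small the right hand side is at most \(\delta\), and Browder's theorem applies. Finally \(e(0,u)=0\), so the only fixed point with \(t=0\) is \(u=0\).
\end{proof}

Only the derivative of the unperturbed map \(f\) has been inverted in this argument. The large second derivative of \(h_{t,u}\) plays no role.

\subsection{Completion of the proof}\label{sec:deriv}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let \(\tau=(t,u)\in\mathcal T\). The derivative of \(h_{t,u}\circ f\) at \(u_{k-1}\) is \(R_{k}A_{k-1}\), where
\[
R_{k}=Dh_{t,u}\big(f_{k-1}(u_{k-1})\big)\cdot\big(Df_{k-1}(u_{k-1})A_{k-1}^{-1}\big)
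\]
is a symplectic matrix. By \eqref{delta}, the second factor is \(I+E_{k}\) with \(\|E_{k}\|\leq g/10\). To compute the first, write \(x_{k}(s)=h_{s,u}(f_{k-1}(u_{k-1}))\). By the variational equation and \eqref{size}, the first factor is
\[
I+J\int_{0}^{t}\Hess F_{y(s)}(x_{k}(s))\,ds+O(g^{2}).
\]
It follows from \eqref{cayley} that \(R_{k}=\mathcal C(S^{\tau}_{k})\), where \(S^{\tau}_{k}\) is symmetric, has norm \(O(g)\), depends continuously on \(\tau\), and satisfies
\[
\Big\|S^{\tau}_{k}-\int_{0}^{t}\Hess F_{y(s)}(x_{k}(s))\,ds\Big\|\leq\frac g{10}+O(g^{2})\leq\frac g5 .
\]

We check the three hypotheses of Proposition \ref{prop:linear}.
\begin{enumerate}
\item The first inequality in \eqref{convex} gives \(\sigma S^{\tau}_{k}\geq-\frac g2I\) for all \(k\) and \(\tau\).
\item For \(\tau=(0,0)\) we have \(S^{\tau}_{k}=0\) for all \(k\).
\item For \(k\in W\) we have \(x_{k}(s)=y_{k}(s)\), by \eqref{follow}. If \(t=1\), the second inequality in \eqref{convex} therefore gives \(\sigma S^{\tau}_{k}\geq4gI\).
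\end{enumerate}
Hence there is \((t,u)\in\mathcal T\) such that the linearized equation along the orbit \(u\) has a non-zero \(N\)-periodic solution. Put \(h=h_{t,u}\) and let \(\tilde z\) be the point \(u_{0}\). Then \(\tilde z\) is fixed by \((h\circ f)^{N}\), and \(1\) is an eigenvalue of the derivative of this map at \(\tilde z\). The orbit of \(\tilde z\) stays within \(C\delta\) of that of \(z\). The estimates in the statement follow from \eqref{norm} and \eqref{ggamma}.
\end{proof}

\section{Bifurcations and tangencies}\label{sec:proofs}

We now combine Theorem \ref{thm:main} with Proposition \ref{prop:gap}. We use repeatedly the fact that if the maps \(f_{j}\) are bounded in \(C^{2}\) and \(\|h_{j}-\id\|_{C^{r}}\to0\), then \(\|h_{j}\circ f_{j}-f_{j}\|_{C^{r}}\to0\).

\subsection{Symplectic diffeomorphisms}

\begin{proof}[Proof of Theorem \ref{thm:symp}]
For (1), we apply Proposition \ref{prop:gap} with \(f_{j}=f\) and \(\mathcal P_{j}=\mathcal P\). It shows that \(\mathcal P\) contains orbits with arbitrarily small gap. Theorem \ref{thm:main}, with \(K=\overline{\mathcal P}\), gives the conclusion.

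For (2), let \(f_{j}\to f\) in \(C^{2}\), with \(f_{j}\) symplectic and Anosov. The periodic points of \(f_{j}\) are dense, because \(f_{j}\) preserves volume. If their gaps were bounded below along a subsequence of indices \(j\), then \(f\) would be Anosov by Proposition \ref{prop:gap}. Hence there are periodic points \(z_{j}\) with \(\gamma(f_{j},z_{j})\to0\), and we apply Theorem \ref{thm:main} to the maps \(f_{j}\).
\end{proof}

\subsection{Local perturbations on surfaces}
The following facts are standard for \(r<2\).

\begin{lemma}\label{lem:local}
Let \(f\) be a \(C^{\infty}\) area-preserving surface diffeomorphism with a non-hyperbolic periodic point \(p\). Each of the following can be achieved by an arbitrarily \(C^{r}\) small, \(C^{\infty}\), area-preserving perturbation:
\begin{enumerate}
\item \(p\) is an elliptic periodic point;
\item there are a disc \(\Delta\) and \(q\geq2\) such that \(\Delta,\dots,f^{q-1}(\Delta)\) are pairwise disjoint and \(f^{q}|\Delta=\id\);
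\item there is a homoclinic tangency.
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(F\) be the first return map at \(p\), written in a Darboux chart centred at \(p\). If \(h\) fixes \(p\) and is supported near \(p\), then replacing \(f\) by \(h\circ f\) replaces the germ of \(F\) by \(h\circ F\).

The matrix \(DF(0)\) has trace in \([-2,2]\), so it is a limit of elliptic matrices of finite order. Any matrix close to the identity in \(SL(2,\R)\) is the derivative at \(0\) of a \(C^{\infty}\) small \(h\), obtained from a quadratic Hamiltonian multiplied by a fixed bump function. We may thus assume that \(DF(0)\) is elliptic and of finite order. This proves (1).

The germ \(DF(0)\circ F^{-1}\) is tangent to the identity. Its generating function, normalized so that the identity corresponds to \(0\), therefore vanishes to third order at the origin. Cutting this function off at a distance \(s\) from the origin gives a function of \(C^{r+1}\) norm \(O(s^{2-r})\). The corresponding map \(h\) is \(C^{r}\) close to the identity, and \(h\circ F=DF(0)\) near \(0\). A sufficiently small disc near \(0\), not containing \(0\), then satisfies (2).

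Finally, take a Hamiltonian supported in \(\Delta\) which has a saddle with a separatrix loop, and let \(h\) be its time \(\varepsilon\) map. Then \((h\circ f)^{q}=h\) on \(\Delta\). The saddle is a hyperbolic periodic point of \(h\circ f\), and its stable and unstable manifolds are tangent along the loop. This proves (3).
\end{proof}

\subsection{Area-preserving diffeomorphisms}
We use two known results on closed connected surfaces.

\begin{itemize}
\item[(A)] A \(C^{\infty}\) generic area-preserving diffeomorphism has a dense set of periodic points \cite{CPZ}; see also \cite{EH}, and \cite{AsaIri} for the Hamiltonian case.
\item[(B)] If a \(C^{2}\) area-preserving diffeomorphism has a compact uniformly hyperbolic invariant set of positive area, then it is Anosov \cite{BV,Xia}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Let \(U\) be a non-empty open set and choose a non-empty open set \(V\) with \(\overline V\subset U\). By (A) there are area-preserving maps \(f_{j}\to f\), converging in \(C^{\infty}\), with dense periodic points. Let \(\mathcal P_{j}\) be the union of the periodic orbits of \(f_{j}\) which meet \(V\), and let \(\gamma_{j}\) be the infimum of their gaps.

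Suppose that \(\gamma_{j}\) is bounded away from \(0\) along a subsequence. By Proposition \ref{prop:gap}, \(f\) then has a uniformly hyperbolic set containing \(V\). By (B) it is Anosov, contrary to our assumption.

Hence \(\gamma_{j}\to0\). Theorem \ref{thm:main} gives \(C^{\infty}\) area-preserving maps \(h_{j}\circ f_{j}\), converging to \(f\) in \(C^{r}\), which for large \(j\) have a non-hyperbolic periodic point in \(U\). The three conclusions now follow from Lemma \ref{lem:local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
Anosov diffeomorphisms form a \(C^{1}\) open set and are structurally stable, and the smooth area-preserving ones are ergodic and transitive. So (1) implies the other conditions.

Suppose that \(f\) is not Anosov. Then it is a \(C^{r}\) limit of maps with a disc \(\Delta\) as in Lemma \ref{lem:local}. Such maps are neither ergodic nor transitive, so (3) and (4) fail. They also have uncountably many periodic points, whereas a \(C^{\infty}\) generic area-preserving diffeomorphism has only countably many \cite{Rob}. Hence (2) fails too.
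\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
For a non-empty open set \(U\), let \(\mathcal G_{U}\) be the set of elements of \(\mathcal D^{r}\) which are Anosov or have an elliptic periodic point in \(U\). Both conditions are \(C^{1}\) open. By Theorem \ref{thm:surface} the closure of \(\mathcal G_{U}\) contains every smooth map, so \(\mathcal G_{U}\) is dense. The intersection of the sets \(\mathcal G_{U}\) over a countable basis of open sets is the required residual set.
\end{proof}

\end{document}
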